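\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem*{loglemma}{Logarithmic lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\frakM}{\mathfrak{M}}
\newcommand{\ind}[1]{\mathbf{1}_{#1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}

\title[Multi-parameter inequality]{Multi-parameter version of Bourgain's inequality:\\ Sharp bounds for arbitrary frequencies}
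\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Bourgain's maximal inequality on $L^2(\RR^d)$ with $d$ independent parameters, for $N$ arbitrary separated frequencies, with a constant of the optimal order $(\log N)^d$. This answers a question of Krause, Mirek and Trojan. The constant is in fact controlled by the additive ranks of the coordinates of the frequencies, which also gives the optimal bound for rational frequencies. Oscillation seminorms obey the same estimate. On $L^p(\RR^d)$ we find the exact order of the constant for $p>2$, and its order up to a power of $\log\log N$ for $1<p<2$.
\end{abstract}

\maketitle

\section{Introduction}
For $n\in\ZZ$ put $A_n=(-2^{-n-1},2^{-n-1})$, and for $n\in\ZZ^d$ put $R_n=A_{n_1}\times\dots\times A_{n_d}$. We call a finite set $\Lambda\subset\RR^d$ \emph{separated} if $\max_i|\lambda_i-\lambda_i'|\ge1$ for all distinct $\lambda,\lambda'\in\Lambda$. For such a set let
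\[
\Pi_nf=\sum_{\lambda\in\Lambda}\calF^{-1}\big(\ind{\lambda+R_n}\calF f\big),
\qquad
\calM_\Lambda f=\sup_{n\in\NN_0^d}|\Pi_nf|,
\]
where $\calF$ is the Fourier transform. In his work on polynomial ergodic averages Bourgain \cite{bou} proved the following.

\begin{loglemma}
If $\Lambda\subset\RR$ is separated and $|\Lambda|\ge2$, then
\[
\|\calM_\Lambda f\|_{L^2}\le C(\log|\Lambda|)^2\|f\|_{L^2}.
\]
\end{loglemma}

Bourgain, Kostyukovsky and Olevski\u{\i} \cite{bko} showed that some growth in $|\Lambda|$ is necessary. Lacey \cite{lac} obtained the constant $C\log\log(Q\sqrt{|\Lambda|})$ for $\Lambda\subset Q^{-1}\ZZ$. Extensions to $L^p(\RR)$ are due to Demeter \cite{dem}, to Nazarov, Oberlin and Thiele \cite{not}, and to Krause \cite{kra}. For smooth cutoffs and $1<p<\infty$ the last paper gives the constant $C_{p,\varepsilon}|\Lambda|^{|1/p-1/2|+\varepsilon}$.

The two-parameter problem was taken up by Krause, Mirek and Trojan \cite{kmt}, with a view to discrete multi-parameter Radon averages (see \cite{hej} for the present state of that subject). For separated $\Lambda\subset Q_1^{-1}\ZZ\times Q_2^{-1}\ZZ$ they proved
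\begin{equation}\label{eq:kmt}
\|\calM_\Lambda f\|_{L^2}\le C\log\log\big(Q_1\sqrt{|\Lambda|}\big)\log\log\big(Q_2\sqrt{|\Lambda|}\big)\|f\|_{L^2},
\end{equation}
and they asked whether rationality can be dispensed with. They also treated oscillations. Given a coordinatewise nondecreasing sequence $(m_k)$ in $\NN_0^d$, set
\[
\calO(a_n:n\in\NN_0^d)=\Big(\sum_k\sup_{m_k\le n\le m_{k+1}}|a_n-a_{m_k}|^2\Big)^{1/2}.
\]
In \cite{kmt} this seminorm is estimated for lacunary sequences on the diagonal, with the square of the loss in \eqref{eq:kmt}.

We remove the rationality assumption, in any number of parameters, with the best possible loss. Define the \emph{rank} $r(\Theta)$ of a finite set $\Theta\subset\RR$ as the least $r\ge0$ for which there are $\gamma_1,\dots,\gamma_r\in\RR$ with
\[
\Theta\subset\ZZ+\big\{\epsilon_1\gamma_1+\dots+\epsilon_r\gamma_r:\epsilon_j\in\{0,\pm1\}\big\}.
\]
Always $r(\Theta)\le|\Theta|$. If $\Theta\subset Q^{-1}\ZZ$, then binary expansions give $r(\Theta)\le\lceil\log_2Q\rceil$. We write $\Lambda_i$ for the set of $i$th coordinates of the points of $\Lambda$.

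\begin{mainthm}\label{thm:A}
There is an absolute constant $C$ such that for every $d\in\NN$, every separated $\Lambda\subset\RR^d$, every sequence $(m_k)$ as above and all $f\in L^2(\RR^d)$,
\[
\|\calM_\Lambda f\|_{L^2}+\big\|\calO(\Pi_nf:n\in\NN_0^d)\big\|_{L^2}
\le C^d\prod_{i=1}^d\log\big(2+r(\Lambda_i)\big)\,\|f\|_{L^2}.
\]
\end{mainthm}

In the rational case this deletes $|\Lambda|$ from \eqref{eq:kmt}, and it removes both the square and the lacunarity from the oscillation estimate. The resulting maximal bound is optimal for all denominators.

\begin{mainthm}\label{thm:B}
Let $N_i,Q_i\in\NN$ for $1\le i\le d$. The supremum of $\|\calM_\Lambda\|_{L^2\to L^2}$ over separated sets $\Lambda\subset\prod_iQ_i^{-1}\ZZ$ with $|\Lambda_i|\le N_i$ is comparable, with constants depending only on $d$, to
\[
\prod_{i=1}^d\log\big(2+\min\{N_i,\log Q_i\}\big).
\]
\end{mainthm}

Our last result covers all exponents. Let $B_{p,d}(N)$ be the supremum of $\|\calM_\Lambda\|_{L^p\to L^p}$ over separated sets $\Lambda\subset\RR^d$ with $|\Lambda|\le N$.

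\begin{mainthm}\label{thm:C}
For $N\ge16$, with constants depending only on $p$ and $d$, we have
\[
B_{2,d}(N)\simeq(\log N)^d,\qquad B_{p,d}(N)\simeq N^{1/2-1/p}\quad\text{for }2<p<\infty,
\]
and
\[
\frac{(\log N)^d}{(\log\log N)^{2d}}\lesssim\frac{B_{p,d}(N)}{N^{1/p-1/2}}\lesssim(\log N)^d\quad\text{for }1<p<2.
\]
\end{mainthm}

Separation is the only hypothesis on $\Lambda$ in Theorem \ref{thm:A}. For $d\ge2$ it cannot be dropped, since the $L^2$ norm may then be as large as a multiple of $|\Lambda|^{1/4}$ (see Remark \ref{rem:sep}).

As in \cite{lac,kmt}, the proof of Theorem \ref{thm:A} applies the Rademacher--Menshov argument to a small set of scales. For us these are the scales at which a short integer combination of $\gamma_1,\dots,\gamma_r$ occurs modulo $1$, and there are only $O(r\log(2r))$ of them. At the other scales we imitate the projections by convolutions with probability measures concentrated on almost periods of the frequencies. Positivity allows us to handle one coordinate at a time. This argument occupies Sections \ref{sec:osc}, \ref{sec:rm} and \ref{sec:log}. The upper bounds for $p\ne2$ are proved independently in Section \ref{sec:lp}, using Junge's noncommutative Doob inequality. All lower bounds are in Section \ref{sec:low}.

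We do not know whether the factor $(\log\log N)^{2d}$ in the range $1<p<2$ can be removed.

\subsection{Notation}
We write $e(x)=e^{2\pi ix}$ and $\TT=\RR/\ZZ$, and $\|\theta\|$ is the distance from $\theta\in\RR$ to $\ZZ$. The relation $X\lesssim Y$ means $X\le CY$, and $X\simeq Y$ means $X\lesssim Y\lesssim X$. The constants are absolute in Sections \ref{sec:rm} and \ref{sec:log}. Elsewhere they may depend on $p$ and $d$. Fourier multipliers are identified with their symbols.

\section{Oscillation seminorm}\label{sec:osc}
For nested projections on $L^2$, oscillations are controlled by the maximal function. Arguments of this kind appear in \cite{msw}.

\begin{lemma}\label{lem:osc}
We have $\|\calO(\Pi_nf:n\in\NN_0^d)\|_{L^2}\le2\|\calM_\Lambda\|_{L^2\to L^2}\|f\|_{L^2}$.
\end{lemma}

\begin{proof}
By separation, the symbol of $\Pi_n$ is the indicator of $\Lambda+R_n$, and these sets decrease in $n$. Hence the functions $f_k=\Pi_{m_k}f-\Pi_{m_{k+1}}f$ satisfy $\sum_k\|f_k\|_{L^2}^2\le\|f\|_{L^2}^2$. For $m_k\le n\le m_{k+1}$ we have
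\[
|\Pi_nf-\Pi_{m_k}f|=|\Pi_nf_k-\Pi_{m_k}f_k|\le2\calM_\Lambda f_k.
\]
It remains to square, sum over $k$ and integrate.
\end{proof}

\section{An iterable Rademacher--Menshov inequality}\label{sec:rm}
Let $T=(T_n:n\in I)$ be a finite family of bounded Fourier multipliers on $L^2(\RR^d)$. Denote by $\frakM(T)$ the $L^2$ norm of the operator $f\mapsto\max_n|T_nf|$. Let $[T]$ be the least constant such that
\[
\frakM\big((T_nS_\alpha)_{n,\alpha}\big)\le[T]\,\frakM(S)
\]
for every finite family $S=(S_\alpha)$ of bounded Fourier multipliers. This quantity depends only on the set of nonzero members of $T$, and it increases with that set. The definition gives at once
\begin{equation}\label{eq:alg}
\frakM(T)\le[T],\qquad[(T_n+T_n')_n]\le[T]+[T'],\qquad[(T_nT_m')_{n,m}]\le[T][T'].
\end{equation}

\begin{lemma}\label{lem:rules}
\begin{enumerate}
\item[(a)] $[T]\le\big\|\big(\sum_n|T_n(\xi)|^2\big)^{1/2}\big\|_{L^\infty(d\xi)}$.
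\item[(b)] Let $I=\bigcup_kI_k$ and let the sets $\Omega_k\subset\RR^d$ be disjoint. If $T_n$ vanishes outside $\Omega_k$ for $n\in I_k$, then $[T]\le\max_k[(T_n)_{n\in I_k}]$.
\item[(c)] If $\nu_1,\dots,\nu_m$ are probability measures on $\RR^d$ and $T_n=\prod_{k\le n}|\widehat{\nu_k}|^2$ for $0\le n\le m$, then $[T]\le2$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a) we bound $\max_{n,\alpha}|T_nS_\alpha f|^2$ by $\sum_n\max_\alpha|S_\alpha T_nf|^2$. In (b) we bound it by $\sum_k\max_{n\in I_k,\alpha}|T_nS_\alpha f_k|^2$, where $\calF f_k=\ind{\Omega_k}\calF f$. Both claims then follow from Plancherel's theorem.

In (c), positivity gives $|T_nS_\alpha f|\le T_ng$ with $g=\max_\alpha|S_\alpha f|$. So it suffices to show that $\|\max_nT_ng\|_{L^2}\le2\|g\|_{L^2}$, for which we recall Rota's argument \cite{rota}. Let $Y_k$ be independent with laws $\nu_k$, and put $Z_n=Y_1+\dots+Y_n$ and $g_n(x)=\EE g(x-Z_n)$. For almost every $z$,
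\[
g_n(z-Z_m+Z_n)=\EE\big(g(z-Z_m)\mid Y_{n+1},\dots,Y_m\big).
\]
We apply Doob's inequality, integrate in $z$ and substitute $z=x+Z_m$. This gives
\[
\int\EE\max_ng_n(x+Z_n)^2\,dx\le4\|g\|_{L^2}^2.
\]
Since $T_ng(x)=\EE g_n(x+Z_n)$, the claim follows.
\end{proof}

\begin{lemma}\label{lem:rm}
Let $E_0\supset\dots\supset E_m$ be measurable subsets of $\RR^d$, and let $0=a_0<\dots<a_J=m+1$ be integers. Then
\[
\big[(\ind{E_n})_{0\le n\le m}\big]\lesssim\log(2J)+\max_{0\le j<J}\big[(\ind{E_n})_{a_j\le n<a_{j+1}}\big].
\]
\end{lemma}

\begin{proof}
Put $E_{m+1}=\emptyset$ and $\Omega_j=E_{a_j}\setminus E_{a_{j+1}}$. For $a_j\le n<a_{j+1}$,
\[
\ind{E_n}=\ind{E_n}\ind{\Omega_j}+\sum_{j<l<J}\ind{\Omega_l}.
\]
By Lemma \ref{lem:rules}(a), (b) and \eqref{eq:alg}, the first term contributes at most the maximum in the statement. In the second term we split the range of $l$ into dyadic intervals, using at most two of each length. For a fixed length the sets $\bigcup_{l\in\Delta}\Omega_l$, with $\Delta$ dyadic of that length, are disjoint. By Lemma \ref{lem:rules}(a), each of the $O(\log(2J))$ lengths therefore contributes at most $2$.
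\end{proof}

\section{Estimates on $L^p$}\label{sec:lp}
Here we prove the upper bounds in Theorem \ref{thm:C} for $p\ne2$. Let $\Lambda$ be separated with $|\Lambda|\le N$, and put $v(u)=(e(-\lambda\cdot u))_{\lambda\in\Lambda}\in\CC^\Lambda$. For every translate $\square$ of $[0,1)^d$,
\begin{equation}\label{eq:sieve}
\int_\square|\langle c,v(u)\rangle|^2\,du\lesssim|c|^2,\qquad c\in\CC^\Lambda.
\end{equation}
This follows on majorizing $\ind{\square}$ by a function with Fourier support in $(-1,1)^d$.

For $s>1$ and a bounded measurable function $h:\RR^d\to\RR$, define
\[
\|h\|_{X_s}=\min\big\{(\tr U^s)^{1/(2s)}:U\ge0,\ h(u)^2\le\langle Uv(u),v(u)\rangle\text{ for all }u\big\},
\]
where $U$ ranges over positive semidefinite matrices on $\CC^\Lambda$. This is a norm. Indeed, if $U_j$ is optimal for $h_j$ and $a_j=\|h_j\|_{X_s}>0$, then $(a_1+a_2)(U_1/a_1+U_2/a_2)$ is admissible for $h_1+h_2$. The norm is monotone in $|h|$ and, by compactness, it respects increasing limits. Jensen's inequality gives $\langle Uv,v\rangle^s\le N^{s-1}\langle U^sv,v\rangle$. Applying \eqref{eq:sieve} to the eigenvectors of $U$, we get
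\begin{equation}\label{eq:local}
\|h\|_{L^{2s}(\square)}\lesssim N^{\frac12-\frac1{2s}}\|h\|_{X_s}.
\end{equation}

We use the following case of Junge's noncommutative Doob inequality \cite{jun}. Let $I_0\subset\ZZ$ be a dyadic interval and let $U_k\ge0$, $k\in I_0$, be matrices of a common size. Then there are matrices $V_k$ such that $|I|^{-1}\sum_{l\in I}U_l\le V_k$ for all dyadic $I\subset I_0$ containing $k$, and
\begin{equation}\label{eq:junge}
\sum_k\tr V_k^s\le\delta_s^s\sum_k\tr U_k^s.
\end{equation}
The constant $\delta_s\ge1$ depends only on $s\in(1,\infty)$. By Junge and Xu \cite{jx}, $\delta_s\lesssim(s-1)^{-2}$ for $1<s\le2$.

Let $M$ be the Hardy--Littlewood maximal operator on $\ZZ$. It acts on sequences $h=(h_k)$ in $X_s$ pointwise in $u$. In the next lemma, the passage to smaller exponents is the usual one for Banach lattices, compare \cite{gmt}.

\begin{lemma}\label{lem:HL}
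Suppose that $p=2s$, or that $1<p<2$ and $1<s\le2$. Then
\[
\|Mh\|_{\ell^p(\ZZ;X_s)}\lesssim\delta_s^{1/2}\|h\|_{\ell^p(\ZZ;X_s)}.
\]
\end{lemma}

\begin{proof}
We may assume that $h\ge0$ and restrict to intervals $I$ of length at most $2^{L-1}$. Shift the dyadic grid by a random element of $\{1,\dots,2^L\}$. With probability at least $1/2$, a given $I$ lies in a shifted dyadic interval of length at most $\min\{4|I|,2^L\}$. By Minkowski's inequality it is thus enough to treat the dyadic maximal operator $M_\Delta$ on one dyadic interval $I_0$.

Put $\kappa=\delta_s^{1/2}$ and let $U_k$ be optimal for $h_k$. By Cauchy--Schwarz, $(M_\Delta h)_k^2\le\langle V_kv,v\rangle$. Hence \eqref{eq:junge} shows that $M_\Delta$ has norm at most $\kappa$ on $\ell^{2s}(X_s)$.

Now let $s\le2$ and $\alpha>0$. Select the maximal dyadic intervals on which the mean of $\|h_k\|_{X_s}$ exceeds $\alpha/\kappa$. Their total length is at most $\kappa\alpha^{-1}\|h\|_{\ell^1(X_s)}$. If $I_0$ itself is not selected, form $g$ by replacing $h$ with its mean on each selected interval. Then $\|g_k\|_{X_s}\le2\alpha/\kappa$ and $\|g\|_{\ell^1(X_s)}\le\|h\|_{\ell^1(X_s)}$, while $M_\Delta h=M_\Delta g$ off the selected intervals. Applying the $\ell^{2s}(X_s)$ bound to $g$, we obtain in either case
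\[
\big|\{k:\|(M_\Delta h)_k\|_{X_s}>\alpha\}\big|\lesssim\kappa\alpha^{-1}\|h\|_{\ell^1(X_s)}.
\]
Marcinkiewicz interpolation completes the proof. Its constant is uniform in $s$, because $p<2<2s\le4$.
\end{proof}

\begin{proof}[Proof of the upper bounds in Theorem \ref{thm:C} for $p\ne2$]
Fix a Schwartz function $\psi$ with $\calF\psi=1$ on $R_0$, and put $F=\psi*(fv)$. Then
\[
\Pi_nf(x)=\big\langle\calF^{-1}(\ind{R_n}\calF F)(x),v(x)\big\rangle.
\]
Let $q=\min\{p,2\}$ and $\square_k=k+[0,1)^d$. The map $g\mapsto\int_\square gv$ has norm $O(1)$ from $L^2(\square)$ to $\CC^\Lambda$ by \eqref{eq:sieve}, and norm at most $\sqrt N$ from $L^1(\square)$. By interpolation,
\[
|F(x)|\lesssim N^{1/q-1/2}\sum_{k\in\ZZ^d}(1+|k|)^{-d-1}\|f\|_{L^p(x+\square_k)}.
\]
Hence $\|F\|_{L^p}\lesssim N^{1/q-1/2}\|f\|_{L^p}$.

We smooth the cutoffs by Zygmund's device, as in \cite[Section 4]{kmt}. Split $F$ into $2^d$ pieces according to the parities of the integers $l_i$ with $\xi_i\in A_{l_i}\setminus A_{l_i+1}$. By the Marcinkiewicz multiplier theorem and its extension to Hilbert space valued functions, each piece $G$ satisfies $\|G\|_{L^p}\lesssim\|F\|_{L^p}$. Let $\chi\in C_c^\infty(A_{-1})$ be equal to $1$ on $A_0$. Then
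\[
\ind{R_n}(\xi)\calF G(\xi)=\prod_i\chi(2^{n_i'}\xi_i)\,\calF G(\xi),
\]
where $n_i'\in\{n_i,n_i+1\}$ has the parity attached to $G$ in the $i$th coordinate.

Put $h_k(u)=\int_{\square_k}|\langle G(y),v(u)\rangle|\,dy$. The matrix $\int_{\square_k}|G|\cdot\int_{\square_k}GG^*/|G|$ is admissible for $h_k$, so $\|h_k\|_{X_s}\le\int_{\square_k}|G|$. Since $n_i'\ge0$, the decay of $\calF^{-1}\chi$ gives, for $x\in\square_k$,
\[
\sup_{n\in\NN_0^d}\big|\big\langle\calF^{-1}(\ind{R_n}\calF G)(x),v(x)\big\rangle\big|\lesssim(M_1\cdots M_dh)_k(x),
\]
where $M_i$ acts in the variable $k_i$. We now use \eqref{eq:local} on each $\square_k$ and apply Lemma \ref{lem:HL} $d$ times. For $p,s$ as in that lemma the result is
\[
\|\calM_\Lambda f\|_{L^p}\lesssim N^{\frac1q-\frac12}N^{\frac12-\frac1{2s}}\delta_s^{d/2}\|f\|_{L^p}.
\]
Take $s=p/2$ if $p>2$, and $s=1+1/\log N$ if $p<2$.
\end{proof}

\section{Multi-parameter logarithmic lemma}\label{sec:log}
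Fix $r\ge1$ and $\gamma\in\RR^r$. For $H\in\NN$ let
\[
\Sigma_H=\{k\cdot\gamma:k\in\ZZ^r,\ \max_j|k_j|\le H\}.
\]
We call $n\in\NN_0$ \emph{$H$-resonant} if $2^{-n-3}<\|\theta\|<2^{-n+1}$ for some $\theta\in\Sigma_H$. The familiar counting argument for dissociated sets shows that such scales are rare.

\begin{lemma}\label{lem:count}
The number of $H$-resonant scales is $O(r\log(2rH))$.
\end{lemma}

\begin{proof}
Let $n_1<\dots<n_m$ be $H$-resonant and congruent modulo $5$, with witnesses $\theta_1,\dots,\theta_m$. Then $\|\theta_{j+1}\|<\|\theta_j\|/2$. If we replace each $\theta_j$ by its representative in $[-1/2,1/2)$, every nontrivial combination with coefficients $0,\pm1$ has modulus in $(0,1)$. Thus the $2^m$ subset sums of $\theta_1,\dots,\theta_m$ are distinct. They lie in $\Sigma_{mH}$, so $2^m\le(2mH+1)^r$. This forces $m\lesssim r\log(2rH)$.
\end{proof}

The next lemma is our substitute for periodicity.

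\begin{lemma}\label{lem:measure}
If $n$ is not $H$-resonant, then there is a symmetric probability measure $\nu$ on $\ZZ$ such that for all $\lambda\in\Sigma_1+\ZZ$ and $\eta\in\RR$,
\begin{gather}
\widehat\nu(\lambda+\eta)=0\quad\text{if }2^{-n-1}\le\|\eta\|<2^{-n},\label{eq:zero}\\
0\le1-\widehat\nu(\lambda+\eta)^2\le8r^2/H+2^{n+5}|\eta|.\label{eq:one}
\end{gather}
\end{lemma}

\begin{proof}
The function $\tau(\xi)=(1-2^{n+2}\|\xi\|)_+$ has nonnegative, even and summable Fourier coefficients $\sigma(y)$. Let $K_H(x)=\sum_k(1-|k|/H)_+e(kx)$ be the Fej\'er kernel, and put $w(k)=\prod_j(1-|k_j|/H)_+$ for $k\in\ZZ^r$. Define
\[
\nu(y)=\frac{\sigma(y)}Z\prod_{j=1}^rK_H(y\gamma_j),\qquad Z=\sum_kw(k)\tau(k\cdot\gamma)\ge1.
\]
Then $\nu$ is a symmetric probability measure, and
\[
\widehat\nu(\xi)=Z^{-1}\sum_kw(k)\tau(\xi-k\cdot\gamma).
\]
If a term of this sum is nonzero at $\xi=\lambda+\eta$, then $\|\eta-\theta\|<2^{-n-2}$ for some $\theta\in\Sigma_H$. For $\eta$ as in \eqref{eq:zero} this would make $n$ $H$-resonant. This proves \eqref{eq:zero}.

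The function
\[
\Delta(\xi)=\Big(\sum_y|1-e(y\xi)|^2\nu(y)\Big)^{1/2}=\big(2-2\widehat\nu(\xi)\big)^{1/2}
\]
is even, $1$-periodic and subadditive. Since $K_H(x)|1-e(x)|^2\le4/H$,
\[
\Delta(\gamma_j)^2\le\frac4{HZ}\sum_y\sigma(y)\prod_{l\ne j}K_H(y\gamma_l)
=\frac4{HZ}\sum_{k:\,k_j=0}w(k)\tau(k\cdot\gamma)\le\frac4H.
\]
Hence $\Delta(\lambda)^2\le4r^2/H$.

Next, suppose that $w(k)\tau(k\cdot\gamma)\ne0$. As $n$ is not $H$-resonant, we have $\|k\cdot\gamma\|\le2^{-n-3}$, so $\tau(k\cdot\gamma)\ge1/2$. The Lipschitz bound for $\tau$ then yields
\[
\tau(\eta-k\cdot\gamma)\ge(1-2^{n+3}|\eta|)\tau(k\cdot\gamma).
\]
Summing with the weights $w(k)$ gives $\widehat\nu(\eta)\ge1-2^{n+3}|\eta|$, that is, $\Delta(\eta)^2\le2^{n+4}|\eta|$. Finally,
\[
1-\widehat\nu(\lambda+\eta)^2\le\Delta(\lambda+\eta)^2\le2\Delta(\lambda)^2+2\Delta(\eta)^2,
\]
which proves \eqref{eq:one}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
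By separation, each $\xi\in\Lambda+R_0$ is uniquely of the form $\lambda+\eta$ with $\lambda\in\Lambda$ and $\eta\in R_0$. For $n\in\NN_0$ let $E_n^i$ be the set of such $\xi$ with $\eta_i\in A_n$. The symbol of $\Pi_{(n_1,\dots,n_d)}$ is $\prod_i\ind{E^i_{n_i}}$. By \eqref{eq:alg}, monotone convergence and Lemma \ref{lem:osc}, it suffices to prove that for all $i$ and $m$,
\begin{equation}\label{eq:goal}
\big[(\ind{E_n^i})_{0\le n\le m}\big]\lesssim\log\big(2+r(\Lambda_i)\big).
\end{equation}
Fix $i$ and $m$ and write $E_n=E_n^i$. Put $r=\max\{1,r(\Lambda_i)\}$, and choose $\gamma\in\RR^r$ with $\Lambda_i\subset\Sigma_1+\ZZ$.

\medskip\noindent\textbf{The resonant scales.}
Divide $\{0,\dots,m\}$ into intervals, starting a new one at each $r^4$-resonant scale. By Lemma \ref{lem:count} there are $O(r\log(2r))$ intervals. In view of Lemma \ref{lem:rm}, the bound \eqref{eq:goal} will follow if each of these intervals $[a,b]$ satisfies
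\begin{equation}\label{eq:block}
\big[(\ind{E_n})_{a\le n\le b}\big]\lesssim1.
\end{equation}

\medskip\noindent\textbf{The remaining scales.}
For $a<n\le b$ let $H_n$ be the largest number $H=2^lr^4$, $0\le l\le m$, such that $n$ is not $H$-resonant. Put $\varepsilon_n=8r^2/H_n$. If $H_n=2^lr^4$ with $l<m$, then $n$ is $2^{l+1}r^4$-resonant. Thus Lemma \ref{lem:count} gives
\begin{equation}\label{eq:eps}
\sum_{a<n\le b}\varepsilon_n\lesssim\sum_{l\ge0}\frac{r\log(2^{l+2}r^5)}{2^lr^2}+m2^{-m}\lesssim1.
\end{equation}
Let $\nu_n$ be the measure of Lemma \ref{lem:measure} for $n$ and $H_n$, and put $\phi_n(\xi)=\widehat{\nu_n}(\xi_i)^2$. By \eqref{eq:zero}, $\phi_n$ vanishes on $E_{n-1}\setminus E_n$. Therefore
\[
\ind{E_n}=\phi_n\ind{E_{n-1}}+(1-\phi_n)\ind{E_n}.
\]
By \eqref{eq:one} the last term can be written as $u_n+v_n$, where $0\le u_n\le\varepsilon_n$ and $0\le v_n\le2^{n+5}|\eta_i|\ind{E_n}$. Put $u_a=\ind{E_a}$. Iterating, we obtain for $a\le n\le b$
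\begin{equation}\label{eq:duhamel}
\ind{E_n}=\sum_{j=a}^nu_j\phi_{j+1}\cdots\phi_n+V_n,\qquad V_n=\sum_{j=a+1}^nv_j\phi_{j+1}\cdots\phi_n.
\end{equation}
All the terms are nonnegative, so $V_n$ vanishes off $E_n$. Hence $V_n\le2^{n+6}|\eta_i|\ind{E_n}$. Since $2^{n+1}|\eta_i|<1$ on $E_n$, we get $\sum_nV_n^2\lesssim1$, and $[(V_n)_n]\lesssim1$ by Lemma \ref{lem:rules}(a).

For fixed $j$, Lemma \ref{lem:rules}(a), (c) and \eqref{eq:alg} give
\[
\big[(u_j\phi_{j+1}\cdots\phi_n)_{j\le n\le b}\big]\le2\|u_j\|_{L^\infty}.
\]
We sum over $j$ in \eqref{eq:duhamel} and use \eqref{eq:eps}. This proves \eqref{eq:block}, and with it the theorem.
\end{proof}

The upper bounds in Theorem \ref{thm:B}, and in Theorem \ref{thm:C} for $p=2$, follow from the two estimates for the rank noted in the introduction.

\section{Lower bounds}\label{sec:low}
The link with rearranged Fourier series in the next lemma is due to \cite{bko}.

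\begin{lemma}\label{lem:transfer}
Let $k_1,\dots,k_m$ be distinct integers and let $Q\ge2^{m+2}$. There is a separated set $\Theta\subset Q^{-1}\ZZ$ with $|\Theta|=m$ such that for every trigonometric polynomial $T$ and every $1<p<\infty$,
\[
\Big\|\max_{l\le m}\Big|\sum_{j\le l}\widehat T(k_j)e(k_jx)\Big|\Big\|_{L^p(\TT)}\le\|\calM_\Theta\|_{L^p\to L^p}\|T\|_{L^p(\TT)}.
\]
\end{lemma}

\begin{proof}
Pick $\theta_j\in Q^{-1}\ZZ\cap(2^{j-m-2},2^{j-m-1})$, and let $\Theta=\{2k_j+\theta_j:1\le j\le m\}$. Take $f(x)=T(2x)\varphi(\varepsilon x)$ with $0\ne\calF\varphi\in C_c^\infty(\RR)$. For small $\varepsilon$ and $1\le l\le m$,
\[
\Pi_{m-l}f(x)=\varphi(\varepsilon x)\sum_{j\le l}\widehat T(k_j)e(2k_jx).
\]
Now compare $L^p$ norms and let $\varepsilon\to0$.
\end{proof}

For $p<2$ we need a rearrangement of part of the Dirichlet kernel whose maximal partial sum is large in $L^1$. The construction borrows three devices: writing formulas as determinants \cite{val}, random factorizations of matrices as used in cryptography \cite{ik}, and random translations \cite{ste}.

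\begin{proposition}\label{prop:rearr}
For all large $N$ there are distinct $k_1,\dots,k_m\in\{0,\dots,N-1\}$ such that
\[
\int_0^1\max_{l\le m}\Big|\sum_{j\le l}e(k_jx)\Big|\,dx\gtrsim\frac{\sqrt N\log N}{(\log\log N)^2}.
\]
\end{proposition}

\begin{proof}
Put $K=\lceil2\log\log N\rceil$, $J=\lfloor c_0K^{-3}\log N\rfloor$ and $n=JK$, where $c_0>0$ is a small absolute constant. We shall prove that the integral can be made $\gtrsim n\sqrt N$. Write $\FF_3=\{0,\pm1\}$, regard these elements also as real numbers, and let $\omega=e(1/3)$.

\medskip\noindent\textbf{Step 1: a determinant.}
For a vector $t$ over $\FF_3$ let $c(t)$ be its last nonzero coordinate, with $c(0)=1$. The unitriangular system
\[
y_0=1,\qquad y_{2i-1}=(1+t_i)y_{2i-2},\qquad y_{2i}=t_i+(1-t_i)y_{2i-1}
\]
gives $y_{2k}=c(t_1,\dots,t_k)$. By Cramer's rule, $c(t_1,\dots,t_k)$ is the determinant of a matrix of order $2k+1$ whose entries are affine in $t$.

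Split $t\in\FF_3^n$ into consecutive blocks $t^1,\dots,t^J$ of length $K$, put $t^{J+1}=0$, and let
\[
\tilde c(t)=\prod_{j=1}^Jc(t^j,t^{j+1})\,c(t^{j+1})\in\{\pm1\}.
\]
Then $\tilde c(t)=\det L(t)$, where $L$ is an affine map into the algebra $\calA$ of all block diagonal matrices over $\FF_3$ with $J$ blocks of order $4K+1$ and $J$ blocks of order $2K+1$. Put $D=2\dim\calA\simeq JK^2$. If $c_0$ is small, then $4(2D^7)^D\le N$.

Let $T_\ell$ be the set of $t\in\FF_3^n$ whose last nonzero coordinate is the $\ell$th. If the nonzero blocks of $t$ form an initial segment, then $\tilde c(t)=c(t)$. This condition fails for a proportion at most $J3^{-K}\le1/4$ of $T_\ell$. Since $|T_\ell|=2\cdot3^{\ell-1}$, we obtain
\begin{equation}\label{eq:corr}
3^{1-\ell}\sum_{t\in T_\ell}c(t)\tilde c(t)\ge1,\qquad1\le\ell\le n.
\end{equation}

\medskip\noindent\textbf{Step 2: an identity on $\FF_3^D$.}
For $x=(u,y)$ and $\xi=(z,w)$ in $\calA^2$ put $x\cdot\xi=\tr(uz-yw)$. In suitable dual bases this is the standard pairing on $\FF_3^D$. Let $W$ be the unitary matrix $3^{-D/2}\omega^{x\cdot\xi}$. Let $\calA^\times$ be the group of invertible elements of $\calA$. On $X=\calA^\times\times\calA$ and $Y=\calA\times\calA^\times$, respectively, define
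\[
g_t(x)=\det u\cdot\omega^{\tr(yu^{-1}L(t))},\qquad h_t(\xi)=\det w\cdot\omega^{-\tr(L(t)w^{-1}z)}.
\]
Because $L$ is affine, $g_t(x)=g_0(x)\omega^{t\cdot b(x)}$ and $h_t(\xi)=h_0(\xi)\omega^{-t\cdot a(\xi)}$ for some maps $a,b$ with values in $\FF_3^n$. In the next sum, summation over $y$ forces $uw=L(t)$, and so does summation over $z$. Hence
\begin{equation}\label{eq:F3}
\sum_{x\in X,\,\xi\in Y}g_t(x)h_t(\xi)W(x,\xi)=|\calA|\sum_{uw=L(t)}\det u\det w=|X|\,\tilde c(t).
\end{equation}

\medskip\noindent\textbf{Step 3: passage to a cyclic group.}
For a large prime $q$ put $R(q)=\lfloor q^{2/3}\rfloor$ and $\vartheta_q(y)=e(-3y^2/(2q))$. For $j,k\in\{0,1,2\}$, with $R=R(q)$, let
\[
W_q(j,k)=\frac{e(1/8)}{R\sqrt q}\sum_{0\le y,z<R}\vartheta_q(y)\vartheta_q(z)\,e\Big(\frac{(j\lfloor q/3\rfloor+y)(k+3z)}q\Big).
\]
The last phase equals $jk/3+3yz/q+O(R/q)$ modulo $1$. Moreover,
\[
\sum_{0\le y,z<R}\vartheta_q(y)\vartheta_q(z)e(3yz/q)=\sum_{0\le l<R}\ \sum_{|y|\le l}\vartheta_q(y).
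\]
By comparison with the Fresnel integral, the inner sum on the right is
\[
e(-1/8)\sqrt{q/3}+O\big(1+l^2/q+q/(l+1)\big).
\]
It follows that $W_q(j,k)=3^{-1/2}\omega^{jk}+O(q^{-1/6}\log q)$.

Choose distinct primes $q_1,\dots,q_{D-1}\in[D^7,2D^7]$. By Bertrand's postulate there is a prime $q_D>2D^7$ such that $P=q_1\cdots q_D\in(N/2,N]$. In the operator norm,
\[
\|W_{q_1}\otimes\dots\otimes W_{q_D}-W\|\le\big(1+O(D^{-7/6}\log D)\big)^D-1\le1/4.
\]
So replacing $W$ by this tensor product changes \eqref{eq:F3} by at most $|X|/4$.

We expand the new sum using the definition of $W_q$. The maps $(j,y)\mapsto j\lfloor q/3\rfloor+y$ and $(k,z)\mapsto k+3z$ are injective modulo $q$. The Chinese remainder theorem identifies $\prod_i\ZZ_{q_i}$ and its dual with $\ZZ_P$, the pairing being $e(x\xi/P)$. We obtain sets $X',Y'\subset\ZZ_P$ of cardinality $\rho=|X|\prod_iR(q_i)\le P/2$, unimodular functions $g,h$ on them, and lifts of $b,a$, all independent of $t$, such that
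\begin{equation}\label{eq:cyclic}
\Big|P^{-1/2}\sum_{x\in X',\,\xi\in Y'}g(x)h(\xi)e(x\xi/P)\,\omega^{t\cdot(b(x)-a(\xi))}-\rho\,\tilde c(t)\Big|\le\frac\rho4.
\end{equation}

\medskip\noindent\textbf{Step 4: an ordering.}
Let $s(\zeta)$ be the first nonzero coordinate of $\zeta\in\FF_3^n$, with $s(0)=0$. Summing first over $t_1,\dots,t_{\ell-1}$, we find
\[
\sum_{\ell=1}^n3^{1-\ell}\sum_{t\in T_\ell}c(t)\omega^{t\cdot\zeta}=i\sqrt3\,s(\zeta).
\]
Together with \eqref{eq:corr} and \eqref{eq:cyclic}, this gives
\[
\Big|\sum_{x\in X',\,\xi\in Y'}g(x)h(\xi)e(x\xi/P)\,s\big(b(x)-a(\xi)\big)\Big|\ge\frac{n\rho\sqrt P}{2\sqrt3}.
\]
Let $\iota(\zeta)$ be the integer whose ternary digits, from the most significant one, represent $\zeta_1,\dots,\zeta_n$. Inspecting the first coordinate in which $a$ and $b$ differ shows that
\[
s(b-a)=3\,\EE_\zeta\sgn\big(\iota(b+\zeta)-\iota(a+\zeta)\big),
\]
where $\zeta$ is uniform in $\FF_3^n$. Fixing a suitable $\zeta$, we get real functions $\beta$ on $X'$ and $\alpha$ on $Y'$ for which
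\[
\Gamma=\sum_{x\in X',\,\xi\in Y'}g(x)h(\xi)e(x\xi/P)\sgn\big(\beta(x)-\alpha(\xi)\big)
\quad\text{satisfies}\quad|\Gamma|\gtrsim n\rho\sqrt P.
\]

\medskip\noindent\textbf{Step 5: filling the group.}
Let $I=\lceil P/\rho\rceil$, and choose $x_1,\dots,x_I,\xi_1,\dots,\xi_I$ independently and uniformly in $\ZZ_P$. Let $X_i$ consist of the points of $X'+x_i$ that lie in no $X'+x_{i'}$ with $i'\ne i$. Define $Y_j\subset Y'+\xi_j$ likewise. For each $x\in X'$, the probability that $x+x_i\in X_i$ is $\pi_0=(1-\rho/P)^{I-1}\ge1/4$. The same holds for $Y'$.

Put $\beta'(x)=\beta(x-x_i)$ on $X_i$ and $\alpha'(\xi)=\alpha(\xi-\xi_j)$ on $Y_j$, and extend both by zero. Let
\begin{align*}
\mathcal K(x,\xi)&=e(x\xi/P)\sgn\big(\beta'(x)-\alpha'(\xi)\big),\\
G_{ij}(x)&=\ind{X_i}(x)\,g(x-x_i)\,e\big(-(x-x_i)\xi_j/P\big),\\
H_{ij}(\xi)&=\ind{Y_j}(\xi)\,h(\xi-\xi_j)\,e(-x_i\xi/P).
\end{align*}
The three phases add up to $(x-x_i)(\xi-\xi_j)/P$. Therefore
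\[
\EE\sum_{x,\xi\in\ZZ_P}\mathcal K(x,\xi)\sum_{i,j}G_{ij}(x)H_{ij}(\xi)=\pi_0^2I^2\Gamma.
\]
Fix translations for which the sum has modulus $\gtrsim InP^{3/2}$. The vectors $(G_{ij}(x))_{i,j}$ and $(H_{ij}(\xi))_{i,j}$ have length at most $\sqrt I$. By Grothendieck's inequality there is a scalar function $H$ with $|H|\le1$ and
\[
\sum_{x\in\ZZ_P}\Big|\sum_{\xi\in\ZZ_P}\mathcal K(x,\xi)H(\xi)\Big|\gtrsim nP^{3/2}.
\]
Splitting $H$ into four functions with values in $[0,1]$ and using convexity, we may take $H=\ind{S}$ with $S\subset\{0,\dots,P-1\}$.

Enumerate $S$ as $k_1,\dots,k_m$ so that $\alpha'(k_j)$ is nondecreasing, and put $S_l(x)=\sum_{j\le l}e(k_jx)$. The inner sum above has modulus at most $3\max_l|S_l(x/P)|$. Finally, $S_l=S_l*V$ for a de la Vall\'ee Poussin kernel with $|V(y)|\lesssim P(1+P\|y\|)^{-2}$. Hence
\[
n\sqrt P\lesssim\frac1P\sum_{x\in\ZZ_P}\max_l|S_l(x/P)|\lesssim\int_0^1\max_l|S_l(x)|\,dx.\qedhere
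\]
\end{proof}

\begin{proof}[Proof of the lower bounds in Theorems \ref{thm:B} and \ref{thm:C}]
If $\Theta_1,\dots,\Theta_d\subset\RR$ are separated, then so is $\Lambda=\prod_i\Theta_i$, and
\[
\calM_\Lambda(f_1\otimes\dots\otimes f_d)=\calM_{\Theta_1}f_1\otimes\dots\otimes\calM_{\Theta_d}f_d.
\]
In particular $B_{p,d}(N)\ge B_{p,1}(\lfloor N^{1/d}\rfloor)^d$, and both theorems reduce to $d=1$. Since $\calM_{\{0\}}$ has norm at least $1$, we may assume that $N$, $N_1$ and $Q_1$ are large.

For $p=2$ we use a theorem of Karagulyan \cite[Theorem 1.1]{kar}. It states that for every $m\ge2$ there is an ordering $k_1,\dots,k_m$ of $\{1,\dots,m\}$ whose maximal partial sum operator has norm $\gtrsim\log m$ on $L^2(\TT)$. We apply Lemma \ref{lem:transfer} with $m=\min\{N_1,\lfloor\log_2Q_1\rfloor-2\}$ for Theorem \ref{thm:B}, and with $m=N$ for Theorem \ref{thm:C}.

For $p>2$, Khinchine's inequality provides signs such that $T(x)=\sum_{0\le k<N}\pm e(kx)$ has $L^p$ norm $O(\sqrt N)$. Let the $k_j$ be the frequencies that carry the more frequent sign. Then $|\sum_je(k_jx)|\gtrsim N$ for $|x|\le1/(10N)$. Lemma \ref{lem:transfer} gives $B_{p,1}(N)\gtrsim N^{1/2-1/p}$.

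For $1<p<2$ take $T(x)=\sum_{0\le k<N}e(kx)$, so that $\|T\|_{L^p(\TT)}\lesssim N^{1-1/p}$. Lemma \ref{lem:transfer} and Proposition \ref{prop:rearr} give
\[
B_{p,1}(N)\gtrsim N^{1/p-1/2}\frac{\log N}{(\log\log N)^2}.\qedhere
\]
\end{proof}

\begin{remark}\label{rem:sep}
For a set $\Lambda\subset\RR^2$ that is not separated, define $\Pi_n$ by the symbol $\ind{\Lambda+R_n}$. Then no logarithmic bound holds. For $0\le j<L$ let $S_j=\{0\le k<L:\cos(2\pi jk/L)\ge0\}$, and put
\[
\Lambda=\big\{(2k+3\cdot2^{-j-3},\ 3\cdot2^{j-L-3}):0\le j<L,\ k\in S_j\big\}.
\]
The point $(2k,0)$ lies in $\Lambda+R_{(j,L-j)}$ exactly when $k\in S_j$, and it is never a boundary point. We have
\[
\sum_{k\in S_j}\cos(2\pi jk/L)\ge\frac12\sum_{0\le k<L}\cos^2(2\pi jk/L)\ge\frac L4.
\]
So $|\sum_{k\in S_j}e(kx)|\ge L/8$ whenever $|x-j/L|\le1/(60L)$. We test on $\varphi(\varepsilon x_1)\varphi(\varepsilon x_2)\sum_{0\le k<L}e(2kx_1)$ as in Lemma \ref{lem:transfer}. This shows that the maximal operator has $L^2$ norm $\gtrsim L^{1/2}\ge|\Lambda|^{1/4}$.
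\end{remark}

\end{document}
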